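\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}\newcommand{\Lalg}{L_{\mathrm{alg}}}
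\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Harder's congruence at arbitrary level]{Humbert surfaces and Harder's congruence for paramodular forms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge4$, let $j\ge2$ be even, and let $f$ be a newform of weight $2k+j-2$ on $\Gamma_0(N)$, with $N$ arbitrary. Let $p>2k+j-2$ be a prime not dividing $NB_{j+2}\prod_{\ell\mid N}(\ell^{j+2}-1)$ at which $\bar\rho_f$ is irreducible. We prove that the eigenvalues $a_\ell(f)+\ell^{k-2}+\ell^{k+j-1}$ occur, modulo the full $p$-part of $\Lalg(k+j,f)$, in the Hecke algebra of Siegel cusp forms of weight $\det^k\otimes\Sym^j$ and paramodular level $N$. This is the congruence conjectured by Harder for $N=1$ and by Fretwell for general $N$. We construct a coherent cohomology class from Humbert surfaces, show that its boundary is divisible by the $L$-value, and prove that it is non-zero modulo $p$ by pulling it back to products of modular curves.
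\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of weight $2k+j-2$ on $\Gamma_0(N)$. For $N=1$, Harder \cite{Ha} conjectured that a large prime dividing the critical value $\Lalg(k+j,f)$ is the modulus of a congruence
\begin{equation}\label{harder}
\lambda_F(\ell)\equiv a_\ell(f)+\ell^{k-2}+\ell^{k+j-1},
\end{equation}
where $F$ is a Siegel cusp eigenform of genus two and weight $\det^k\otimes\Sym^j$. Bergstr\"om and Dummigan \cite{BD} placed this in a general conjecture that allows ramification. Fretwell \cite[Conjecture 2.1]{Fr} made the level precise: for every $N$, the form $F$ should be a newform for the paramodular group $K(N)$.

When $j=0$ and $f$ has a Saito--Kurokawa lift, the right side of \eqref{harder} is the eigenvalue of that lift. Congruences of this kind were obtained by Brown \cite{Br} and Katsurada \cite{Ka}. For $j>0$ there is no holomorphic form to start from. In level one, Chenevier and Lannes \cite{CL} proved Harder's original example. Atobe, Chida, Ibukiyama, Katsurada and Yamauchi \cite{A1,A2} and Katsurada and Takeda \cite{KT} proved the congruence under auxiliary hypotheses, such as the non-vanishing modulo $p$ of further $L$-values and of a Fourier coefficient. For $N>1$ there is numerical evidence \cite{BFG,Fr}, and several instances were proved by Dummigan, Pacetti, Rama and Tornar\'ia \cite{DPRT}.

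We prove the congruence for every level $N$, square-free or not, with no auxiliary non-vanishing hypothesis on $f$. Suppose that $k\ge4$, that $j\ge2$ is even, that $\bar\rho_f$ is irreducible, and that
\[
p>2k+j-2,\qquad p\nmid NB_{j+2}\prod_{\ell\mid N}(\ell^{j+2}-1).
\]
If the chosen prime above $p$ divides $\Lalg(k+j,f)$, then \eqref{harder} holds for an eigenform $F$ of level $K(N)$ and all $\ell\nmid Np$. This form is new when $N$ is the conductor of $\bar\rho_f$. In the Hecke algebra the congruence holds modulo the whole $L$-value; see Theorem \ref{main}. Fretwell's formulation also allows $k=3$, $\ell=p$ and the finitely many further primes $p$ excluded here, and it asserts newness in all cases. We do not prove those parts of it.

In Ribet's work \cite{Ri}, an Eisenstein series becomes cuspidal modulo $p$ because an $L$-value divides its constant term. Our substitute for the Eisenstein series is a class $\xi$ in the first coherent cohomology of the paramodular threefold. It is a combination of Humbert surfaces weighted by the Eisenstein series of weight $j+2$. The construction is a coherent analogue of the Yoshida lift \cite{Yo}, in the style of Kudla and Millson \cite{KM}; related pushforward classes appear in \cite{LPSZ}. The boundary of $\xi$ is a modular symbol divisible by $\Lalg(k+j,f)$. The additional cusps present at non-square-free level contribute only oldforms.

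The main difficulty is to prove that $\xi$ is non-zero modulo $p$. We pull it back to products of modular curves and find a product of two critical values of $f$, twisted by a character of $3$-power conductor and by its inverse. We then show that both values can be made units at once. For a single value, results of this kind are due to Kim and Sun \cite{KS}.

\section{Notation}

Throughout, $k\ge4$, $j\ge2$ is even, and
\[
\kappa=k-2,\qquad \nu=j+2,\qquad w=2\kappa+\nu=2k+j-2.
\]
We fix a newform $f\in S_w(\Gamma_0(N))$, a prime $p>w$ with $p\nmid N$, and an isomorphism $\overline\Q_p\simeq\C$. Thus $p\ge11$. We assume that $\bar\rho_f$ is irreducible, hence absolutely irreducible. The prime-to-$3$ part of $N$ is $N'$.

Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, enlarged when necessary, with uniformizer $\varpi$ and residue field $\F$. We write $x\sim y$ when $x$ is a $p$-adic unit times $y$. The mod $p$ cyclotomic character is $\omega$. Since $p>4$, semisimple residual representations of a given dimension at most four are determined by their traces.

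Put $e(x)=e^{2\pi ix}$. We also view $e$ as a character of $\A_f/\widehat\Z=\Q/\Z$, and give $\widehat\Z$ volume one. For $\delta=\sm abcd$ let $\delta^*$ be the adjugate and $J(\delta,\tau)=c\tau+d$. In weight $r$ put
\[
(h\|\delta)(\tau)=(\det\delta)^{r-1}J(\delta,\tau)^{-r}h(\delta\tau).
\]
Petersson products are not divided by the volume. We set
\[
G(\tau)=\tfrac12\zeta(1-\nu)+\sum_{n\ge1}\sigma_{\nu-1}(n)e(n\tau),
\qquad \epsilon_\ell=\ell^{k-2}+\ell^{k+j-1}.
\]
The series $G$ is $p$-integral, since $\nu<p-1$.

A \emph{coefficient vector} is a finitely supported $\OO$-valued function $\mathbf c$ on the positive integers prime to $p$. It defines a functional $\lambda_{\mathbf c}(h)=\sum\mathbf c(n)a_n(h)$ on $M_w(\Gamma_0(N))$.

\section{Modular symbols and twisted $L$-values}

\subsection{Periods}
Let $\Symb$ be the module of $\Gamma_0(N)$-invariant $\OO$-linear forms on $\mathrm{Div}^0(\mathbb P^1(\Q))\otimes\OO[z]_{\le w-2}$. Let $\phi^\pm$ generate the $f$-eigenspaces on which $\diag(-1,1)$ acts by $\pm1$. Define $\Omega^\pm$ by writing the symbol $\int f(z)P(z)\,dz$ as $\Omega^+\phi^++\Omega^-\phi^-$. For $\chi$ primitive of conductor $R$ prime to $p$, and $1\le s\le w-1$, put $L(s,f,\chi)=\sum\chi(n)a_n(f)n^{-s}$ and
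\begin{equation}\label{birch}
\Lalg(s,f,\chi)=\frac{(s-1)!\,L(s,f,\chi)}{(2\pi i)^s\Omega^\pm}
\sim\sum_{b\bmod R}\bar\chi(b)\,\phi^\pm\bigl(\{b/R,\infty\}\otimes(z-b/R)^{s-1}\bigr).
\end{equation}
The sign is the one for which the terms $b$ and $-b$ agree. Set $\LL=\Lalg(k+j,f)$. It is non-zero by absolute convergence, and $\LL\sim\Lalg(k-2,f)$ by the functional equation.

\begin{lemma}\label{functional}
There is a coefficient vector $\mathbf c_f$ such that $\lambda=\lambda_{\mathbf c_f}$ is a unit multiple of $h\mapsto\langle h,f\rangle/\Omega^+\Omega^-$. The operator $\sum\mathbf c_f(n)T_n$ maps $\Symb$ into $\OO\phi^++\OO\phi^-$.
\end{lemma}

\begin{proof}
Let $\T_{\mathfrak m}$ be the local component at $f$ of the full Hecke algebra. Since $p>w$, $p\nmid N$ and $\bar\rho_f$ is irreducible, both modules $\Symb^\pm_{\mathfrak m}$ are free of rank one over $\T_{\mathfrak m}$ \cite[Theorem 2.1]{FJ}. (The underlying multiplicity one statement passes from $\Gamma_1(N)$ to $\Gamma_0(N)$ by inclusion of symbols.) The cup product, twisted by the Fricke involution, is a perfect Hecke-bilinear pairing between them, and $[\phi^+,\phi^-]\sim\langle f,f\rangle/\Omega^+\Omega^-$, as in \cite{Hi}.

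By freeness, $\phi\mapsto[\phi,\phi^-]\phi^+$ is an element $t_f\in\T_{\mathfrak m}$. The integral functional $a_1\circ t_f$ on cusp forms has the required form.

The operator $q\,d/dq$ is injective on mod $p$ cusp forms of weight $w<p$ \cite{Kz}. Hence $a_1\circ t_f$ is an $\OO$-combination of the $a_n$ with $p\nmid n$. Compose this combination with a polynomial in the $T_\ell$, $\ell\nmid Np$, that fixes $f$ and kills the Eisenstein series. Such a polynomial exists over $\OO$ because $\bar\rho_f$ is irreducible. This gives $\mathbf c_f$.

Finally, $\sum\mathbf c_f(n)T_n$ is killed by every $T_r-a_r(f)$ on $M_w(\Gamma_0(N))$. By Eichler--Shimura the same holds on $\Symb$.
\end{proof}

\subsection{Simultaneous non-vanishing}
We use two results on primes.
\begin{itemize}
\item Suppose $16\mid v$, $(u,v)=1$ and $((u-1)/2,v)=1$. For some $\beta>1/4$ there are $\gg x/\log^2x$ primes $r\le x$ with $r\equiv u\pmod v$ such that every odd prime factor of $r-1$ exceeds $x^\beta$ \cite[Lemma 1]{HB}.
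\item Three fixed distinct primes generate a subgroup of $\F_r^\times$ of order at most $y$ for only $O(y^{4/3})$ primes $r$ \cite{GM}.
\end{itemize}
It follows that, for infinitely many $r$ in such a progression, the three primes generate a subgroup containing all squares. The next argument is modelled on the division chains of \cite{CW,MRS}.

\begin{lemma}\label{chain}
Let $L=3^aL'$ with $a\ge1$, $3\nmid L'$ and $16\mid L'$. Let $U$ be generated by $\sm1L01$ and $\sm10L1$, and let $v_0={}^t(1,3^{a+1})$. For every $\gamma\in\Gamma(3^aL)$, the orbit $U\gamma v_0$ contains vectors ${}^t(b,3^n)$ with $n$ arbitrarily large.
\end{lemma}

\begin{proof}
Start from ${}^t(b,c)=\gamma v_0$. We may change $b$ by multiples of $Lc$, and $c$ by multiples of $Lb$. These moves preserve $b\equiv1\pmod{3^aL}$ and $c\equiv3^{a+1}\pmod L$.

First make $c$ negative. By Dirichlet's theorem, make $|b|$ a prime larger than $|c|+1$. Both signs of $b$ are available. They give opposite values of $(c/|b|)$, because $(4c/\cdot)$ is an odd character. Choose the sign for which $(c/|b|)=1$.

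Take distinct primes $g_1,g_2,g_3\equiv1\pmod{3^aL}$ different from $|b|$, and put $g=g_1g_2g_3$. The powers of $3$ that are $1$ modulo $L'$ have open closure in $\prod\Z_{g_i}^\times$. Choose $\alpha\ge1$ such that this closure contains all elements that are $1$ modulo $g^\alpha$.

We can move $c$ to $3^ar$ for any $r$ satisfying
\[
r\equiv3\pmod{L'g^\alpha},\qquad r\equiv2\pmod3,\qquad r\equiv c/3^a\pmod b.
\]
This progression meets the conditions above. Take $r$ to be a prime for which $\langle g_1,g_2,g_3\rangle$ contains the squares modulo $r$. Since $b\equiv1\pmod{12}$, reciprocity gives $(b/r)=(r/|b|)=1$. We can therefore move $b$ to an integer $b'=g_1^{e_1}g_2^{e_2}g_3^{e_3}$. By the choice of $\alpha$, there are arbitrarily large $n$ with $3^n\equiv3^ar\pmod{Lb'}$. One more move finishes the proof.
\end{proof}

\begin{proposition}\label{nonvanishing}
There are primitive characters $\chi$ of arbitrarily large $3$-power conductor, with $\chi(-1)=(-1)^\kappa$, such that $\Lalg(w-1,f,\chi)$ and $\Lalg(\nu,f,\bar\chi)$ are both units.
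\end{proposition}

\begin{proof}
Fix $\F$ containing the cube roots of unity, and let $3^\mu$ exactly divide $\#\F^\times$. Let $\phi$ be the reduction of $\phi^+$ or $\phi^-$, and put $u(x)=\sm1x01$. For $\zeta\in\F$ of order $3^\mu$ define
\[
\phi_\zeta=\sum_{t\bmod3^\mu}\zeta^t\,\phi\|u(t/3^\mu).
\]
This symbol is invariant under $\Gamma(3^{2\mu}N)$. We apply Lemma \ref{chain} with $L=16\cdot3^{2\mu}Np$, and put $x_0=3^{-a-1}$.

Let $\psi$ be $\phi$, or $\phi_\zeta$ if that is non-zero. For a polynomial $P$, the map
\[
h_{\psi,P}(\gamma)=\psi(\{\gamma x_0,x_0\}\otimes P)
\]
is a homomorphism $\Gamma(L)\to\F$ that kills $U$. We claim that it is non-zero on $\Gamma(3^aL)$ when $P\ne0$. The polynomials for which it vanishes there form an $\SL_2(\F_p)$-stable subspace, and $\Sym^{w-2}$ is irreducible. So if the claim fails, $\psi$ is a boundary symbol on $\Gamma(3^aL)$. Then $a_\ell(f)\equiv2$ for all primes $\ell\equiv1\pmod{3^aL}$. This forces $\bar\rho_f$ to have abelian image, a contradiction.

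Next we show that $\phi_\zeta\ne0$. The group $\Gamma_0(3^{2\mu}N)$ and the matrix $\diag(-1,1)$ permute the $\phi_\zeta$ transitively, up to sign. If one vanishes, then all do, and summing over $\zeta$ shows that $\phi$ is fixed by $u(1/3)$. The Hecke relation at $3$ becomes
\[
3\,\phi\|\diag(1,3)=a_3(f)\phi-\phi\|\diag(3,1),
\]
where the last term is omitted if $3\mid N$. By this relation, invariance under $u(3^{-i})$ implies invariance under $u(3^{-i-1})$. Thus $\phi(\{x,\infty\}\otimes1)$ is constant on $\Z[1/3]$. Lemma \ref{chain} then makes $h_{\phi,1}$ vanish on $\Gamma(3^aL)$, contrary to the claim.

Now let $\chi$ have conductor $3^n$ with $n>2\mu$, and put $\zeta=\bar\chi(1+3^{n-\mu})$. The trace of $\chi(b)$ from $\F(\chi)$ to $\F$ vanishes unless $b\equiv\pm1\pmod{3^{n-\mu}}$. The degree of this extension is a power of $3$. Suppose \eqref{birch} vanishes modulo $\varpi$. Multiplying it by $\chi(b)$ and taking the trace gives
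\begin{equation}\label{trace}
\phi_\zeta\bigl(\{x,\infty\}\otimes(z-x)^{s-1}\bigr)=0
\qquad(x=b/3^n,\ b\equiv1\bmod3^\mu).
\end{equation}
For $x=\gamma x_0$ with $\gamma\in\Gamma(L)$, we have $x\equiv x_0\pmod p$. The left side of \eqref{trace} is then a constant plus $h_{\phi_\zeta,P}(\gamma)$, with $P=(z-x_0)^{s-1}$. Its zero set in $\Gamma(3^aL)$ is empty or a coset of a subgroup of index at least $p$.

Fix $\zeta$. The two $L$-values give two such sets, one for $\zeta$ and one for $\zeta^{-1}$. Choose $\gamma$ outside both. Lemma \ref{chain} gives $x=b/3^n$, with $n$ arbitrarily large, at which both instances of \eqref{trace} fail. Any $\chi$ modulo $3^n$ with the required parity and the given $\zeta$ will do.
\end{proof}

\subsection{Choice of the character}
The following is Ribet's argument \cite{Ri}.

\begin{lemma}\label{ribet}
Let $h$ be a cusp eigenform of weight $2\le r<p-1$ and level $M$ prime to $p$. Suppose that $\bar\rho_h^{\mathrm{ss}}=\psi_1\oplus\psi_2\omega^{r-1}$, with $\psi_1,\psi_2$ unramified at $p$. Put $\psi=\psi_1\psi_2^{-1}\omega^{1-r}$, and assume that $\psi\ne\omega$ on the decomposition group at every $\ell\mid M$. Then $\psi$ occurs in the $p$-class group of the field it cuts out.
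\end{lemma}

\begin{proof}
The form $h$ is ordinary, since otherwise $\bar\rho_h$ is irreducible at $p$ \cite{Ed}. Ribet's lemma gives a lattice whose reduction is a non-split extension with submodule $\psi_1$. By ordinarity it splits at $p$. For $\ell\mid M$, local duality and the Euler characteristic formula show that every class in $H^1(\Q_\ell,\psi)$ is unramified. The extension class is thus non-zero and everywhere unramified. Restrict it to the field cut out by $\psi$, whose degree is prime to $p$.
\end{proof}

For $\chi$ primitive of conductor $R=3^n$, $n\ge2$, put
\[
m=R^2N',\qquad
E(u)=\sum_{t\ge1}\sum_{d\mid t}\chi(t/d)\bar\chi(d)d^{2\kappa-1}e(tu)\in M_{2\kappa}(\Gamma_0(R^2)).
\]

\begin{corollary}\label{character}
There are such $\chi$, with $R$ arbitrarily large and $\chi(-1)=(-1)^\kappa$, for which the following hold.
\begin{enumerate}
\item $\Lalg(w-1,f,\chi)$, $\Lalg(\nu,f,\bar\chi)$, $L(1-\kappa,\bar\chi)$ and $L(1-2\kappa,\bar\chi^2)$ are units.
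\item $\bar\chi(\ell)\ell^\kappa\not\equiv\pm1\pmod\varpi$ for $\ell\mid N'$.
\item There is an operator $\prod_{r\in S}(T_r-\alpha_r)$, with $\alpha_r\in\OO$, that kills $S_{2\kappa}(\Gamma_0(m))$ and multiplies $E$ by a unit. Here $S$ is a finite set of primes $r\nmid2mp$ with $r\not\equiv\pm1\pmod p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\chi$ from Proposition \ref{nonvanishing}. By Washington's theorem \cite{Wa}, the $p$-class groups of $\Q(\mu_{3^np})$ stabilize as $n$ grows. The class number formula then shows that $L(0,\bar\chi\omega^{\kappa-1})$ and $L(0,\bar\chi^2\omega^{2\kappa-1})$ are units for large $R$. The Kummer congruences give (1). Part (2) holds because the order of $\chi(\ell)$ tends to infinity with $R$.

By (2), Lemma \ref{ribet} and Washington's theorem, no eigenform $h\in S_{2\kappa}(\Gamma_0(m))$ has $\bar\rho_h^{\mathrm{ss}}=\bar\rho_E$ when $R$ is large. Suppose the two traces agreed at almost all primes $r\not\equiv\pm1\pmod p$. Then the non-zero virtual representation $\bar\rho_h-\bar\rho_E$ would be invariant under twisting by $\omega^2$. The determinant of its positive part would give $\omega^4=1$, which is false. So for each newform $h$ of level dividing $m$ we can choose a separate prime $r$ with $a_r(h)\not\equiv a_r(E)$. Put $\alpha_r=a_r(h)$.
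\end{proof}

\section{Cohomology classes attached to Humbert surfaces}

\subsection{The paramodular threefold}
Write vectors of $\Q^4$ as rows $(c,d)=(c_1,c_2,d_1,d_2)$, with alternating form $c\cdot d'-d\cdot c'$. We realize $K(N)$ as the stabilizer in $\Sp_4(\Q)$ of
\[
\Lambda_0=\Z\oplus N\Z\oplus\Z\oplus\Z.
\]
A point $Z=\sm\tau zz{\tau'}$ of the Siegel half-space gives the abelian surface with period lattice $\{cZ+d:(c,d)\in\Lambda_0\}$.

Let $X/\OO$ be a smooth toroidal compactification of the moduli stack of these $(1,N)$-polarized surfaces, with boundary divisor $D$ \cite{FC,La}. Coherent cohomology does not depend on the cone decomposition, which we refine freely. For local arguments we add full level structure at a large prime $q_0\nmid Np$ with $q_0^4\not\equiv1\pmod p$. This cover has degree prime to $p$, so the statements descend by taking invariants.

Let $\mathbb E$ be the Hodge bundle and put
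\[
\V=\Sym^{w-2}\mathbb E\otimes(\det\mathbb E)^{4-k}.
\]
The corresponding representation acts on homogeneous polynomials in $v=(v_1,v_2)$ by $\rho(A)P(v)=(\det A)^{4-k}P(vA)$. For a similitude $\gamma$ with lower blocks $C_\gamma,D_\gamma$, put $(\Psi|\gamma)(Z)=\rho(C_\gamma Z+D_\gamma)^{-1}\Psi(\gamma Z)$. For $\ell\nmid Np$ define
\[
T(\ell)\Psi=\ell^{k+j-1}\sum_\gamma\Psi|\gamma.
\]
Here $\gamma$ has similitude $\ell$, and $\Lambda_0\gamma/\ell\Lambda_0$ runs over the Lagrangians of $\Lambda_0/\ell\Lambda_0$. On an automorphic representation, $T(\ell)$ is $\ell^{(w-1)/2}$ times the trace of the unitary Satake parameter. This agrees with the usual normalization in weight $\det^k\otimes\Sym^j$.

We use the vanishing theorem of Lan and Suh \cite{LS}, made explicit for $\GSp_4$ in \cite[\S5]{CG}. Suppose $2\le a-b\le p-2$. Over $\F$, the sheaf $\Sym^{a-b}\mathbb E\otimes(\det\mathbb E)^b(-D)$ has no $H^3$ if $a\ge3$, and no $H^2$ or $H^3$ if $a+b\ge6$. Apply this to $(k+j,4-k)$ and to its Serre dual weight $(k-1,3-k-j)$. We get
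\begin{equation}\label{vanishing}
H^2(X_\F,\V(-D))=0,\qquad H^0(X_\F,\V)=0.
\end{equation}
In particular $H^2(X,\V(-D))=0$, and $H^1(X,\V)$ is torsion-free.

\subsection{The classes}
Let $x$ be a $2\times4$ rational matrix whose rows pair to $Q(x)=n>0$. Write $x=x_0\gamma$, where $x_0$ has rows $(1,0,0,0)$ and $(0,0,1,0)$, and $\gamma$ has similitude $n$. Define a polar part, that is, a meromorphic section modulo holomorphic sections, by
\[
P_x=n^{k+j-1}\left(\frac{G(\tau)\,v_1^{k+j-1}v_2^{k-3}}{2\pi iz}\right)\Big|\gamma.
\]
It is supported on the Humbert surface $H_x=\gamma^{-1}\{z=0\}$.

Let $\delta,\delta'\in\GL_2^+$ have the same determinant, and let them act on the first and second coordinates. This multiplies the polar part in parentheses by $(\det\delta)^{-\nu}$ and replaces $G$ by $G\|\delta$. Hence $P_x$ does not depend on $\gamma$. Displaying the dependence on $G$, we also get
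\begin{equation}\label{left}
P^G_{\delta x}=(\det\delta)^{\kappa-1}P_x^{G\|\delta}.
\end{equation}
For $p\nmid n$ put
\[
\mathcal Z(n)=\sum_{x\in\SL_2(\Z)\backslash\Lambda_0^2,\ Q(x)=n}P_x.
\]
This sum is locally finite and $K(N)$-invariant. It is defined over $\OO$. Indeed, we may take $\gamma\in\GSp_4(\Z_{(p)})$, and Kodaira--Spencer identifies $2\pi i\,dz$ with the product of the standard differentials on the two elliptic curves.

We now extend $\mathcal Z(n)$ to $X$. At a zero-dimensional cusp, choose coordinates over $\Z_{(p)}$ in which the Lagrangian is $\{c=0\}$ and the lattice meets it in $\Z^2$. We can arrange that the lattice projects onto
\[
N_1\Z\oplus N_2\Z,\qquad N_1\mid N_2,\quad N_1N_2=N,
\]
in the $c$-coordinates. Modulo $\SL_2(\Z)$, the $x$ for which $H_x$ passes through this cusp have rows $(c,d)$ and $(0,d')$. Put $c'=(-d_2',d_1')$, and let $A$ be the matrix with rows $c,c'$. Then $\det A=n$. Taking $\gamma$ block triangular with upper left block $A$ gives
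\begin{equation}\label{corner}
P_x=\frac{G(\tau_x)\,(v\cdot c)^{k+j-1}(v\cdot c')^{k-3}}{2\pi i\,(cZ+d)\cdot c'},
\qquad \tau_x=(\gamma Z)_{11}.
\end{equation}

For bounded $n$, the walls $W_A=\{Y>0:cY\cdot c'=0\}$ are locally finite and fall into finitely many orbits. Refine the cone decomposition so that they are unions of cones. In a toric chart, each branch of the closure of $H_x$ is then obtained by setting a character equal to a root of unity of order prime to $p$. Over a one-dimensional cusp it is given by a torsion section. These branches are smooth, they meet the boundary strata properly, and $G(\tau_x)$ is regular on them.

So $\mathcal Z(n)$ is a section of $\V(H)/\V$, where $H$ is the closure of its support. For a coefficient vector $\mathbf c$, let
\[
\xi(\mathbf c)\in H^1(X,\V)
\]
be the coboundary of $\sum\mathbf c(n)\mathcal Z(n)$. Over $\C$, its Serre pairing is given by integrating residues along the Humbert surfaces. Its formation therefore commutes with Hecke correspondences. By torsion-freeness this holds over $\OO$ as well.

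The following is a form of Eichler's commutation relation.

\begin{lemma}\label{hecke}
For $\ell\nmid Np$,
\[
T(\ell)\mathcal Z(n)=\mathcal Z(n\ell)+\epsilon_\ell\mathcal Z(n)+\ell^{w-1}\mathcal Z(n/\ell).
\]
Hence $T(\ell)\xi(\mathbf c)=\xi(\mathbf c')$, where $\lambda_{\mathbf c'}=\lambda_{\mathbf c}\circ(T_\ell+\epsilon_\ell)$.
\end{lemma}

\begin{proof}
The left side is the sum of the $P_x$ with $Q(x)=n\ell$, each counted once for every Lagrangian modulo $\ell$ that contains its rows. When $x\bmod\ell$ has rank $2$, $1$ or $0$, this number is $1$, $1+\ell$ or $(1+\ell)(1+\ell^2)$. It equals
\[
1+\ell\cdot\#\{\text{lines in }\F_\ell^2\text{ killed by }x\}+\ell^3\,\mathbf 1[x\equiv0].
\]
The first term gives $\mathcal Z(n\ell)$. A line killed by $x$ corresponds to a factorization $x=\delta x'$ with $\det\delta=\ell$. By \eqref{left}, the second term gives $\ell^\kappa(1+\ell^{\nu-1})\mathcal Z(n)$. Since $P_{\ell x}=\ell^{w-4}P_x$, the third gives $\ell^{w-1}\mathcal Z(n/\ell)$.
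\end{proof}

\section{Restriction to the boundary}

Let $H^1_!$ be the image of $H^1(X,\V(-D))$ in $H^1(X,\V)$. Write $D=D'\cup D''$. Here $D'$ is the union of the components that dominate one-dimensional cusps, and $D''$ is the reduced preimage of the zero-dimensional cusps. After refinement, $D''$ is a divisor and $D'$ is a disjoint union of elliptic surfaces over modular curves. Let $\underline\omega$ denote the Hodge line bundle on a modular curve.

\begin{lemma}\label{inject}
Over $\OO/\LL$, the map $H^1(D,\V)\to H^1(D'',\V)$ is injective.
\end{lemma}

\begin{proof}
It suffices to show that $H^1(D',\V(-D''))=0$ over $\F$. Let $\pi$ be the fibration of a component of $D'$, and let $C$ be the cuspidal divisor of its base. The sheaf $\OO_{D'}(-D'')$ has direct images $\OO(-C)$ and $\underline\omega^{-1}(-C)$ in degrees $0$ and $1$. This is standard for the semistable model, and is unchanged by toric blow-ups.

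On $D'$, the bundle $\mathbb E$ is an extension of the trivial bundle by $\pi^*\underline\omega$. On a smooth fibre, the extension class is the differential of a polarization of degree prime to $p$, so it is non-zero. The induced filtration of $\V$ has graded pieces $\pi^*\underline\omega^i$ for $4-k\le i\le k+j$.

The connecting map from $\pi_*$ of the $i$th piece to $R^1\pi_*$ of the next is $k+j-i$ times this class. It is a non-zero endomorphism of $\underline\omega^i(-C)$, since $p>w-2$, and hence an isomorphism. Therefore
\[
\pi_*\V(-D'')=\underline\omega^{k+j}(-C),\qquad R^1\pi_*\V(-D'')=\underline\omega^{3-k}(-C).
\]
The first sheaf has no $H^1$ and the second has no $H^0$.
\end{proof}

\begin{proposition}\label{boundary}
We have $\xi(\mathbf c_f)\in H^1_!+\LL H^1(X,\V)$.
\end{proposition}

\begin{proof}
By \eqref{vanishing} and Lemma \ref{inject}, it suffices to show that $\xi(\mathbf c_f)$ vanishes on $D''$ modulo $\LL$. Work at one cusp, with the notation of \eqref{corner}. On the toric cover of $D''$ the bundle $\V$ is constant, with fibre a module $V$ of polynomials, and $G(\tau_x)$ restricts to $a_0(G)$.

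Fix $A$, and let $n_A$ be the content of $c'$. The vector $d$ runs over a coset of $\Z^2$ modulo $\Z d'$. So $d\cdot c'$ runs $n_A$ times over a coset of $n_A\Z$. By the partial fraction expansion of the cotangent, the sum of \eqref{corner} over $d$ restricts to the polar part of
\[
a_0(G)P_A\,\frac{q_A+1}{2(q_A-1)},
\]
where
\[
P_A=(v\cdot c)^{k+j-1}(v\cdot c')^{k-3},\qquad q_A=e\bigl((cZ+d)\cdot c'/n_A\bigr).
\]
The fraction has limits $\mp1/2$ on the two sides of $W_A$.

Given a chamber of the wall arrangement, subtract from each fraction its limit on that chamber. Then sum over $A$ modulo $\pm1$, with weights $\mathbf c_f(\det A)$. On a stratum of $D''$ whose cone lies in the closed chamber, only the finitely many walls containing that cone contribute. We obtain local lifts of the polar part, and they differ by the constants $a_0(G)\mathbf c_f(\det A)P_A$ across the walls.

Let $\Gamma\subset\SL_2(\Z)$ stabilize $N_1\Z\oplus N_2\Z$. The jumps define a class in $H^1(\Gamma,V)$, dual to the locally finite cycle
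\[
a_0(G)\sum_{A/\pm1}\mathbf c_f(\det A)\,W_A\otimes P_A.
\]
If this class vanishes modulo $\LL$, the local lifts can be corrected by constants so that they glue, which is what we need. Now $H^0(\Gamma,V\otimes\F)=0$, so $H^1(\Gamma,V)$ is torsion-free and is dual to the module of modular symbols. It remains to pair the cycle with an arbitrary integral symbol $\phi$.

Identify the cone modulo scalars with the upper half-plane. Then $W_A\otimes P_A$ is the translate by $A^*$ of $\{0,\infty\}\otimes v_1^{k+j-1}v_2^{k-3}$. Conjugation by $\sm01{-1}0$ changes $\Gamma$ to $\Gamma_0(M)$, with $M=N_2/N_1$, and changes $A^*$ to ${}^tA$. It changes this basic symbol to $\mathbf e=\pm\{0,\infty\}\otimes z^i$, where $i$ is $k-3$ or $k+j-1$.

The first column of ${}^tA$ is ${}^t(N_1\alpha,N_2\beta)$. Group the matrices by $t=(\alpha,M)$, and write ${}^tA=B\diag(tN_1,1)$. Then $B$ runs over the matrices defining $T_{n/tN_1}$ in level $M/t$. So the terms with $\det A=n$ contribute
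\[
a_0(G)\mathbf c_f(n)\sum_{t\mid M}\Bigl(\bigl(T_{n/tN_1}\Tr^M_{M/t}\phi\bigr)\big\|\diag(tN_1,1)\Bigr)(\mathbf e).
\]
As a function of $n$, the summand indexed by $t$ is the $n$th coefficient of $h_t(tN_1u)$, for some $h_t\in M_w(\Gamma_0(M/t))$. If $tN_1>1$, this form is old in level $N$ and is killed by $\lambda$.

Thus the pairing vanishes unless $N_1=1$. In that case it is $a_0(G)\bigl(\sum\mathbf c_f(n)T_n\phi\bigr)(\mathbf e)$, which is divisible by $\LL$ by Lemma \ref{functional} and \eqref{birch}.
\end{proof}

\section{Pullbacks to products of modular curves}

Fix $\chi$, $R$, $m$ and $S$ as in Corollary \ref{character}, with $N\mid RN'$. Put
\[
g(\tau)=\tfrac12\sum_{(c,d)=1}\chi(d)(c\tau+d)^{-\kappa}.
\]
When $\kappa=2$ we use Hecke summation. This is a holomorphic form with character on $\Gamma^0(R)$, the group with upper right entry divisible by $R$. It is $p$-integral because $L(1-\kappa,\bar\chi)$ is a unit.

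\subsection{Residues}
For an integer $t$ prime to $3$ let
\[
\Lambda_t=\{(c,d):c_1-tc_2/R\in\Z,\ c_2\in N\Z,\ d_1\in\Z,\ d_2+td_1/R\in\Z\}.
\]
Call $\Lambda=\Lambda_0\gamma$, with $\gamma\in\Sp_4(\Z_{(p)})$, a \emph{test lattice} if it agrees with some $\Lambda_t$ away from $S$. Let $W_i$ be the plane with coordinates $c_i,d_i$. For every test lattice,
\begin{equation}\label{divisible}
\text{the alternating form on }\Lambda\cap W_i\text{ is divisible by }R\qquad(i=1,2).
\end{equation}
Choose a principal congruence subgroup $\Gamma'\subset\Gamma^0(R)$, of level supported on $S\cup\{3\}$, that preserves $\Lambda$ when it acts on $W_1$. Its index $I$ in $\Gamma^0(R)$ is prime to $p$.

The map $(\tau,\tau')\mapsto\gamma\diag(\tau,\tau')$ comes from a prime-to-$p$ isogeny. It defines a map over $\OO$ from a product of open modular curves to $X$. Suppose $p\nmid n$ and $R\nmid n$. Then the image of neither the generic nor the special fibre lies in the support of $\mathcal Z(n)$. Indeed, a map from an elliptic curve to a generic product lands in one factor, and \eqref{divisible} applies.

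Restrict $\mathcal Z(n)|\gamma$ to $z=0$ and evaluate at $v=(0,1)$. The result has weight $4-k$ in $\tau$ and weight $k+j$ in $\tau'$. Multiply by $2\pi i\,g(\tau)d\tau$, sum the residues on the open modular curve of level $\Gamma'$, and divide by $-I$. This gives a $p$-integral form $\Phi_n(\Lambda)$ in $\tau'$.

Write $x=(x_1,x_2)$, where $x_i$ is the $2\times2$ matrix formed by the columns $c_i,d_i$. Then $Q(x)=\det x_1+\det x_2$.

\begin{lemma}\label{residue}
We have
\begin{equation}\label{Phi}
\Phi_n(\Lambda)=\frac1I\sum_{\substack{x\in\SL_2(\Z)\backslash\Lambda^2/\Gamma'\\ \det x_1,\,\det x_2>0,\ Q(x)=n}}\bigl(G\cdot(g\|x_1^*)\bigr)\big\|x_2.
\end{equation}
\end{lemma}

\begin{proof}
On $z=0$ the equation of $H_x$ is $x_1\tau=x_2\tau'$, so both determinants must be positive. By equivariance under $\SL_2(\mathbb R)^2$ we may assume that $x_1=\alpha$ and $x_2=\beta$ are positive scalars. Then $x=x_0\diag(A,A)$ with $A=\sm\alpha\beta{-\beta}\alpha$. The off-diagonal entry of $AZA^{-1}$ is $\alpha\beta(\tau'-\tau)/n$, and $(0,1)A^{-1}=(\beta,\alpha)/n$. The powers of $n$ cancel, and $P_x$ restricts to
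\[
\frac{\alpha^{\kappa-2}\beta^{\kappa+\nu-2}G(\tau')}{2\pi i(\tau'-\tau)}.
\]
This gives the stated term.
\end{proof}

We use \eqref{Phi} as the definition of $\Phi_n$ for all $n\ge1$, and extend it linearly to combinations of test lattices.

\subsection{A generating series}

\begin{proposition}\label{test}
There is an $\OO$-linear combination of test lattices for which, up to a constant,
\[
\sum_{n\ge1}a_m(\Phi_n)e(nu)=h(u)+h_1(u)+h_2(u).
\]
Here $h\in M_w(\Gamma_0(N))$ and $\lambda(h)$ is a unit. The forms $h_1$ and $h_2$ have weights $\kappa$ and $\kappa+\nu$, and level $\Gamma_1(L)$ for some $L$ prime to $p$.
\end{proposition}

Steps 2--4 below are a version of the Doi--Naganuma kernel calculation of \cite{Za} and of Selberg's product formula for the Shimura lift \cite{Ci}.

\begin{proof}
\emph{Step 1: the combination.}
Identify a combination of lattices $\Lambda$ with the corresponding combination $\varphi(x_1,x_2)$ of the characteristic functions of $\Lambda^2$. This is a Schwartz function on $\Mat_2(\A_f)^2$. For a function of a matrix with columns $\mathbf a,\mathbf b$, define the partial Fourier transform
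\[
\hat\varphi(\mathbf a,\mathbf B)=\int_{\A_f^2}\varphi(\mathbf a,\mathbf b)\,e(\det(\mathbf b,\mathbf B))\,d\mathbf b.
\]
Apply it in both variables. The lattice $\Lambda_t$ gives the characteristic function of
\[
y_1-ty_2/R\in\Mat_2(\Z),\qquad y_2\in\mathcal Y:=\Mat_2(\Z)\diag(N,1).
\]
We start from $\sum_{t\bmod R}\chi(t)\Lambda_t$ and modify it at each $r\in S$.

The Siegel parabolic of $\Sp_4(\Q_r)$ acts on $\hat\varphi$ in two ways. Its Levi subgroup acts by linear substitutions in $(y_1,y_2)$, up to powers of $r$. Its unipotent radical multiplies by additive characters of $\det y_1$, $\tr(y_2^*y_1)$ and $\det y_2$. Taking $\OO$-combinations, we may multiply by any locally constant $\OO$-valued function of these three quantities.

Let $\mathbf 1_r$ be the characteristic function of $\Mat_2(\Z_r)$. Let $\eta_r(Y)$ count the maximal orders adjacent to $\Mat_2(\Z_r)$ that contain $Y$. It vanishes unless $\tr Y,\det Y\in\Z_r$, and in that case
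\[
\eta_r(Y)=\mathbf 1_r(rY)+\Bigl(\frac{(\tr Y)^2-4\det Y}{r}\Bigr)\mathbf 1_r(Y)
+r\sum_{t\bmod r}\mathbf 1_r\Bigl(\frac{Y-t}{r}\Bigr).
\]
For integral $Y$ this counts eigenlines modulo $r$. For non-integral $Y$, the orders containing $Y$ form a subtree, which is at distance one exactly when $rY$ is integral.

Put $Y=y_2^{-1}y_1$ on the locus $\det y_2=m$. The last formula uses only the operations just described. So there is an $\OO$-combination of test lattices such that, for $\det y=m$,
\begin{equation}\label{schwartz}
\begin{split}
\hat\varphi(yY,y)={}&\mathbf 1_{\mathcal Y}(y)\sum_{t\bmod R}\chi(t)\,
\mathbf 1\bigl[y(Y-t/R)\text{ is integral away from }S\bigr]\\
&\times\prod_{r\in S}\bigl(r^{\kappa-1}\eta_r-\alpha_r\mathbf 1_r\bigr)(Y).
\end{split}
\end{equation}

Let $\varphi_y(x)$ be the inverse partial Fourier transform of $\hat\varphi(\cdot,y)$. We claim that
\begin{equation}\label{equivariance}
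\varphi_y(x\gamma)=\bar\chi(d)\varphi_y(x)\qquad\bigl(\gamma=\sm***d\in\Gamma^0(R)\bigr).
\end{equation}
Write $y=(\mathbf y_1,\mathbf y_2)$. At $3$, the term indexed by $t$ is supported on $\mathbf a\equiv t\mathbf y_1/R$, $\mathbf b\equiv0$, where it equals $e(-t\det(\mathbf b,\mathbf y_2)/R)$. Since $R\mid\det y$, replacing $x$ by $x\gamma$ replaces $t$ by $dt$.

At any other prime $r$, the function $\hat\varphi(\cdot,y)$ is a combination of characteristic functions of lattices $\alpha\Mat_2(\Z_r)\beta$, with $\beta$ upper triangular and $\det\alpha\beta$ a unit. The inverse transform of such a function is a character of $\det x$ times a multiple of the characteristic function of $\beta_{11}\alpha\Mat_2(\Z_r)$. It is right $\SL_2(\Z_r)$-invariant. This proves \eqref{equivariance}.

\emph{Step 2: the coefficient in $\tau'$.}
Put
\[
K_y(\tau,u)=\sum_{x\in\GL_2^+(\Q)/\Gamma^0(R)}\varphi_y(x)\,(g\|x^*)(\tau)\,e(u\det x).
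\]
Let a superscript $+$ denote removal of the constant term in $\tau$. We claim that
\begin{equation}\label{unfold}
\sum_na_m(\Phi_n)e(nu)=\sum_{y\in\SL_2(\Z)\backslash\mathcal Y,\ \det y=m}
\bigl((GK_y)^+\|y\bigr)\big|_{\tau=u},
\end{equation}
where $y$ is taken upper triangular and acts in $\tau$.

In the generating series of \eqref{Phi}, first sum over $x_1$. Write
\[
\frac{G(\tau)}I\sum_{x_1\in\GL_2^+(\Q)/\Gamma'}\varphi(x_1,x_2)(g\|x_1^*)(\tau)e(u\det x_1)
=\sum_\mu H_\mu(x_2;u)e(\mu\tau).
\]
Take $x_2=\sm ab0d$, with $a,d>0$ and $b\in\Q/d\Z$. Put $d'=m/a$ and $\mu=dd'$. The pair $(a,d)$ contributes
\[
a^{\kappa+\nu-1}e(adu)\int_{\A_f}H_\mu\bigl(\sm ab0d;u\bigr)e(bd')\,db
\]
to the left side of \eqref{unfold}. On the right side take $y=\sm a{b'}0{d'}$, with $b'\in\Q/d'\Z$. The exponent $\mu>0$ contributes
\[
a^{\kappa+\nu-1}e(adu)\int_{\A_f}\hat H_\mu\bigl(\sm a{b'}0{d'};u\bigr)e(db')\,db'.
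\]
The two integrals agree by Fourier inversion.

\emph{Step 3: modularity.}
Unfold $g$ by means of \eqref{equivariance}. This gives
\[
K_y(\tau,u)=\sum_x\varphi_y(x)(\det x)^{\kappa-1}(x_{11}-x_{21}\tau)^{-\kappa}e(u\det x),
\]
where $x\in\GL_2^+(\Q)$ is taken modulo $\pm\sm1{R\Z}01$. Fix the first column $\mathbf a$. The Fourier transform, in the variable $\det x$, of the sum of $\varphi_y$ over the second column is $\beta\mapsto R\hat\varphi((\mathbf a,\beta\mathbf a),y)$. The Lipschitz formula therefore gives
\[
K_y(\tau,u)=C_\kappa\sum_{y_1}\hat\varphi(y_1,y)\bigl((1,-\tau)\,y_1\,{}^t(u,1)\bigr)^{-\kappa},
\qquad C_\kappa=\frac{R(\kappa-1)!}{2(-2\pi i)^\kappa}.
\]
The sum is over rational matrices of rank one with non-zero first column.

Let $K_y^*$ be the same sum over all matrices of rank one. Writing $y_1$ as a column times a row shows that $K_y^*$ is a finite sum of products of weight $\kappa$ Eisenstein series in $\tau$ and in $u$. The difference $K_y^*-K_y$ is a weight $\kappa$ Eisenstein series in $\tau$ alone. For $\kappa=2$ we use Hecke summation in each variable. The coefficients transform by $\chi\ne1$ under scalars in $\Z_3^\times$, so they have mean zero and no non-holomorphic terms arise.

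Replacing $(GK_y)^+$ by $GK_y^*$ thus changes \eqref{unfold} by a constant and by forms of weights $\kappa$ and $\kappa+\nu$, of level prime to $p$. Averaging these over $u\mapsto u+1$ gives $h_1$ and $h_2$.

Put $q_Y(u)=(1,-u)\,Y\,{}^t(u,1)$. Since $(1,-yu)y=mJ(y,u)^{-1}(1,-u)$, the remaining term is
\[
h=\sum_y(G\|y)F_y,\qquad
F_y(u)=C_\kappa\sum_{\operatorname{rank}Y=1}\hat\varphi(yY,y)\,q_Y(u)^{-\kappa}.
\]
If $3\mid y$, the condition in \eqref{schwartz} depends only on $t$ modulo $R/3$, so $F_y=0$. The other $y$ form the double coset $\SL_2(\Z)\diag(m,1)\Gamma_0(N)$.

Let $F_0\in M_{2\kappa}(\Gamma_0(m))$ be the series $F_{\diag(m,1)}$ formed with $S$ empty. We have $q_{\gamma^{-1}Y\gamma}(u)=(\det\gamma)^{-1}J(\gamma,u)^2q_Y(\gamma u)$. Hence the factor $r^{\kappa-1}\eta_r$ in \eqref{schwartz} applies $T_r$ to $F_0$, and
\begin{equation}\label{h}
h=m^{\nu-1}\Tr^m_N\Bigl(G(mu)\prod_{r\in S}(T_r-\alpha_r)F_0\Bigr).
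\end{equation}

\emph{Step 4: the Eisenstein part of $F_0$.}
For $Y$ of rank one, $q_Y$ has discriminant $(\tr Y)^2$. The terms with $\tr Y\ne0$ contribute to no constant term. The nilpotent $Y$ give the Eisenstein part of $F_0$.

For nilpotent $Y$ write $q_Y=(\theta/m)(c'u+d)^2$ with $(c',d)=1$. The integrality conditions are
\[
\theta\in\Z,\qquad m\mid\theta c'^2,\qquad -\theta c'd/m\equiv t/R\pmod\Z.
\]
They say that $c'=Rc$, $3\nmid\theta cd$, $N'\mid\theta c$ and $t\equiv-\theta cd/N'\pmod R$. Put $\psi(n)=\bar\chi(n)n^\kappa$. Summing over $\theta$ produces the factor $C_\kappa L(\kappa,\chi)\sim L(1-\kappa,\bar\chi)\sim1$. So the Eisenstein part is a unit times
\[
\sum_{(c,d)=1}\chi(cd)\,\psi\bigl((N',c)\bigr)(Rcu+d)^{-2\kappa}.
\]
Since $L(1-2\kappa,\bar\chi^2)$ is a unit, for $a\mid N'$ we also have
\[
E(au)\sim\sum_{(c,d)=1}\chi(cd)\,\psi\bigl((a,c)\bigr)^2(Rcu+d)^{-2\kappa}.
\]
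We therefore solve $\psi((N',c))=\sum_{a\mid N'}b_a\psi((a,c))^2$, one prime at a time. At $\ell^e\parallel N'$, taking differences in the valuation of $c$ gives
\[
\sum_{a=0}^eb_{\ell^a}=1,\qquad
\sum_{a=i}^eb_{\ell^a}=\frac{\psi(\ell)^{1-i}}{1+\psi(\ell)}\quad(1\le i\le e).
\]
The global coefficient $b_1$ is thus $\prod_{\ell\mid N'}\psi(\ell)/(1+\psi(\ell))$. It is a unit by Corollary \ref{character}(2). By part (3) of that corollary, the last factor in \eqref{h} equals $\sum_{a\mid N'}b_a'E(au)$, with $b_1'$ a unit.

\emph{Step 5: the inner product.}
For $a>1$, the form $G(mu)E(au)$ is old at a prime dividing $N'$, so it is orthogonal to $f$. Hence
\[
\lambda(h)\sim\langle G(mu)E,f\rangle_{\Gamma_0(m)}/\Omega^+\Omega^-.
\]
Next, $\langle G(mu/d)E,f\rangle=0$ for every square-free $d>1$ dividing $m$. If $d$ has a prime factor in $N'$, this again follows from newness of $f$. If $d=3$, then $G(mu/3)$ and $f$ have level $m/3$, while $E$ has trace zero to that level because its conductor is $R^2$.

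So we may replace $G(mu)$ by
\[
\sum_{d\mid m}\mu(d)d^{-\nu}G(mu/d)=\frac{\zeta(1-\nu)}2\prod_{\ell\mid m}(1-\ell^{-\nu})
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(m)}J(\gamma,u)^{-\nu}.
\]
By the Rankin--Selberg formula \cite{Sh}, the last sum contributes $(w-2)!(4\pi)^{1-w}$ times the value at $s=w-1$ of
\[
\sum_na_n(E)a_n(f)n^{-s}=\frac{L(s,f,\chi)L(s-2\kappa+1,f,\bar\chi)}{\zeta^{(m)}(2s+2-w-2\kappa)}.
\]
Here $\zeta^{(m)}$ omits the Euler factors at $m$. At $s=w-1$ the denominator is $\zeta^{(m)}(\nu)$. Also $\zeta(1-\nu)/2\zeta(\nu)=(\nu-1)!/(2\pi i)^\nu$. As $w-1$ and $\nu$ have opposite parity, we obtain
\[
\lambda(h)\sim\Lalg(w-1,f,\chi)\,\Lalg(\nu,f,\bar\chi)\sim1.\qedhere
\]
\end{proof}

\section{Congruences with paramodular forms}

We first use the pullbacks to bound the divisibility of our classes. Since $g$ is not cuspidal, the residue theorem has boundary terms. We remove them with Hecke operators.

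\begin{proposition}\label{primitive}
Let $\mathbf c$ be a coefficient vector with $\lambda_{\mathbf c}=\alpha\lambda$. If $\xi(\mathbf c)\in\LL H^1(X,\V)$, then $\alpha\in\LL\OO$.
\end{proposition}

\begin{proof}
Over $\OO/\LL$ there is a section $\Psi$ of $\V(H)$ with polar part $\sum\mathbf c(n)\mathcal Z(n)$. A point of $D'\setminus D''$ carries an extension of an elliptic curve by $\mathbb G_m$. By the order of the point we mean the order of this extension class. The divisor $H$ meets $D'\setminus D''$ in points of order dividing some $n_0$ prime to $p$.

Now choose $\chi$, with $R$ larger than $Nn_0^2$ and than every element of the support of $\mathbf c$. Take the test lattices of Proposition \ref{test}. The cusps of their $\tau$-curves map to points of $D'$ of order dividing some $n_1$ prime to $p$. None of these orders divides $n_0$. Otherwise $\Lambda\cap W_2$ would contain $n_0$ times the period lattice of the elliptic quotient, and \eqref{divisible} would give $R\mid Nn_0^2$.

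Let $n'$ run over square-free integers prime to $p$, to all levels in use, to $n_0n_1$ and to the support of $\mathbf c$. By Lemma \ref{hecke}, the section
\[
\Psi_{n'}=\prod_{\ell\mid n'}(T(\ell)-\epsilon_\ell)\Psi
\]
has polar part $\sum\mathbf c(n)\mathcal Z(nn')$. Apply the residue theorem to its pullbacks on the complete $\tau$-curves, with $\tau'$ generic. Then take the $m$th Fourier coefficient in $\tau'$. Proposition \ref{test} gives
\begin{equation}\label{relation}
\alpha\lambda(h)a_{n'}(f)+\sum_n\mathbf c(n)a_{nn'}(h_1+h_2)\equiv\beta(n')\pmod\LL,
\end{equation}
where $\beta(n')$ is the contribution of the cusps.

We determine how $\beta$ depends on $n'$. At a point of finite order prime to $p$, the bundle $\mathbb E$ splits canonically, so $\V$ has a component $\underline\omega^{k+j}$. Let $\mathcal M$ be the module of weight $k+j$ forms over $\OO/\LL$ on the curve of points whose order divides $n_1$ but not $n_0$. Let $\mathrm{ev}$ denote restriction to this curve followed by projection to that component. Then $\beta(n')$ is a fixed linear functional of $\mathrm{ev}(\Psi_{n'})$.

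Let $\mathcal R$ be the module of sections of $\V$ on $D'$, over $\OO/\LL$, with at most simple poles along the closure of the points of order dividing $n_0$. Both $\mathcal R$ and $\mathcal M$ are finite, and $\Psi|_{D'}\in\mathcal R$.

On $D'$ write $T(\ell)=A_\ell+B_\ell$, according to the action on the degenerating variable $\tau$. Operators attached to distinct primes commute.
\begin{itemize}
\item The operator $A_\ell$ comes from the $\ell+1$ cosets with $\tau\mapsto\ell\tau$. It is a sum of pullbacks along $\ell$-isogenies of the fibres, and these preserve the orders under consideration. On the component $v=(0,1)$, its automorphy factor is $\ell^{k+j-1}J(\delta,\tau')^{-k-j}$. So $\mathrm{ev}\circ A_\ell=T_\ell\circ\mathrm{ev}$, where $T_\ell$ is the weight $k+j$ Hecke operator on $\mathcal M$.
\item The operator $B_\ell$ comes from the cosets with $\tau\mapsto(\tau+*)/\ell$. It is a sum of traces along $\ell$-isogenies, so it preserves $\mathcal R$. Filter $\mathcal R$ by the regular sections, by polar parts, and by the filtration of $\V$ in Lemma \ref{inject}. The graded pieces embed in spaces of elliptic modular forms. On each of them $B_\ell$ is a Hecke operator, up to a fixed power of $\ell$ and diamond operators.
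\end{itemize}
It follows that $\beta(n')$ is a matrix coefficient of $\prod_{\ell\mid n'}(T_\ell+B_\ell-\epsilon_\ell)$ on $\Hom(\mathcal R,\mathcal M)$. The residual eigenvalue systems on this module have the form
\[
\ell\longmapsto\tr\sigma_1(\mathrm{Frob}_\ell)+\tr\sigma_2(\mathrm{Frob}_\ell)-\epsilon_\ell.
\]
Here $\sigma_1,\sigma_2$ are semisimple of dimension two, and $\det\sigma_1=\omega^{\kappa+\nu-1}$ on inertia at $p$.

If such a system agreed with $a_\ell(f)$ for almost all $\ell$, then
\[
\sigma_1\oplus\sigma_2\simeq\bar\rho_f\oplus\omega^\kappa\oplus\omega^{\kappa+\nu-1}.
\]
As $\bar\rho_f$ is irreducible, $\sigma_1$ would be $\bar\rho_f$ or the sum of the two characters. In both cases $\det\sigma_1=\omega^{w-1}$, which is impossible because $\omega^\kappa\ne1$. The systems occurring in $h_1$ and $h_2$ also differ from that of $f$, by the same comparison of determinants.

Each of these finitely many systems $\eta$ thus satisfies $\eta(\ell)\not\equiv a_\ell(f)\pmod\varpi$ for infinitely many $\ell$. Apply to \eqref{relation} the operations $b(n')\mapsto b(\ell n')-\eta(\ell)b(n')$ at enough distinct such primes, with $\eta(\ell)$ lifted to $\OO$. They kill $\beta$ and the terms coming from $h_1$ and $h_2$. They multiply the first term by a unit. Since $\lambda(h)$ is a unit, $\alpha\in\LL\OO$.
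\end{proof}

We need the following facts about automorphic forms. The space $H^1_!\otimes\C$ is a Hodge graded piece of the inner cohomology of the local system of highest weight $(k+j-3,k-3)$ \cite[Chapter VI]{FC}. This weight is regular. So the Hecke action is semisimple, and it comes from cuspidal representations $\Pi$ of $\PGSp_4(\A)$ with $K(N)$-fixed vectors and with $\Pi_\infty$ in the discrete series \cite{LiS}.

By Arthur's classification \cite{Ar,GT}, described for paramodular forms in \cite{Sc}, regularity leaves two possibilities for $\Pi$.
\begin{itemize}
\item $\Pi$ is of \emph{general type}, that is, its transfer to $\GL_4$ is cuspidal. Then $\Pi$ remains automorphic when $\Pi_\infty$ is replaced by the holomorphic member of its packet. Its eigenvalues therefore occur in the space $S^{\mathrm{gen}}_{k,j}(K(N))$ of holomorphic cusp forms of general type and weight $\det^k\otimes\Sym^j$.
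\item $\Pi$ is of \emph{Yoshida type}. Then its eigenvalues are $a_\ell(f')+\ell^\kappa a_\ell(g')$, for newforms $f'$ and $g'$ of weights $w$ and $\nu$, with trivial character and unramified outside $N$.
\end{itemize}

\begin{theorem}\label{main}
Let $k\ge4$, let $j\ge2$ be even, and let $N\ge1$. Let $f\in S_{2k+j-2}(\Gamma_0(N))$ be a newform. Suppose that $p>2k+j-2$, that $p\nmid N$, that $\bar\rho_f$ is irreducible, and that $\varpi\mid\Lalg(k+j,f)$.
\begin{enumerate}
\item The assignment
\[
T(\ell)\longmapsto a_\ell(f)+\ell^{k-2}+\ell^{k+j-1}\qquad(\ell\nmid Np)
\]
defines a surjection onto $\OO/\Lalg(k+j,f)$ from the $\OO$-algebra generated by these operators on $H^1_!$.
\item Suppose also that $p\nmid B_{j+2}\prod_{\ell\mid N}(\ell^{j+2}-1)$. Then the same holds for the algebra they generate on $S^{\mathrm{gen}}_{k,j}(K(N))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\theta$ be the homomorphism to $\OO$ defined by this assignment on the polynomial ring in the $T(\ell)$. Suppose a polynomial $t$ kills $H^1_!$. By Proposition \ref{boundary}, $t\xi(\mathbf c_f)\in\LL H^1(X,\V)$. By Lemma \ref{hecke}, $t\xi(\mathbf c_f)=\xi(\mathbf c)$ with $\lambda_{\mathbf c}=\theta(t)\lambda$. Proposition \ref{primitive} gives $\theta(t)\in\LL\OO$. This proves (1).

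For (2), we show that no system of Yoshida type is congruent to $\theta$. Otherwise
\[
\bar\rho_{f'}^{\mathrm{ss}}\oplus\bigl(\bar\rho_{g'}^{\mathrm{ss}}\otimes\omega^\kappa\bigr)
\simeq\bar\rho_f\oplus\omega^\kappa\oplus\omega^{\kappa+\nu-1}.
\]
If $\bar\rho_{f'}$ were reducible, then $f'$ would be ordinary, and one of its two characters would be unramified at $p$. Neither character on the right is unramified at $p$. Hence $\bar\rho_{f'}\simeq\bar\rho_f$ and $\bar\rho_{g'}^{\mathrm{ss}}=1\oplus\omega^{\nu-1}$.

Since $\ell^\nu\not\equiv1\pmod p$ for $\ell\mid N$, Lemma \ref{ribet} shows that $\omega^{1-\nu}$ occurs in the class group of $\Q(\mu_p)$. Herbrand's theorem gives $p\mid B_\nu$, contrary to hypothesis.

There is therefore a polynomial $t_0$ that kills all systems of Yoshida type in $H^1_!$, with $\theta(t_0)$ a unit. If $t$ kills $S^{\mathrm{gen}}_{k,j}(K(N))$, then $tt_0$ kills $H^1_!$. By (1), $\theta(t)\in\LL\OO$.
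\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{main}(2), there is a holomorphic cusp eigenform $F$ of weight $\det^k\otimes\Sym^j$ and level $K(N)$, of general type, such that
\[
\lambda_F(\ell)\equiv a_\ell(f)+\ell^{k-2}+\ell^{k+j-1}\pmod\varpi\qquad(\ell\nmid Np).
\]
If $\bar\rho_f$ has conductor $N$, then $F$ is a paramodular newform of level $N$.
\end{corollary}

\begin{proof}
The kernel of $\theta$ modulo $\varpi$ is a maximal ideal of the Hecke algebra in Theorem \ref{main}(2). That algebra is finite and flat over $\OO$, so a minimal prime inside this ideal gives $F$, after enlarging $\OO$.

The Galois representation of $F$ has residual semisimplification $\bar\rho_f\oplus\omega^{k-2}\oplus\omega^{k+j-1}$. Its prime-to-$p$ conductor is thus divisible by that of $\bar\rho_f$. By local--global compatibility \cite{Ca} and the theory of paramodular newforms \cite{RS,Sc}, this conductor is the minimal paramodular level of the representation generated by $F$. That level divides $N$, and the last assertion follows.
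\end{proof}

\end{document}
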